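\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\chr}{\chi_{\mathrm r}}
\newcommand{\chg}{\chi_{\mathrm g}}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\allowdisplaybreaks[1]

\begin{document}

\title{The untrapped Fr\"ohlich electron:\\ Boltzmann equation and quantum diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
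\maketitle

\begin{abstract}
\noindent
We derive a linear Boltzmann equation from the Fr\"ohlich Hamiltonian without cutoffs. The error bound holds for every coupling constant $\alpha$ and over a polynomially large number of mean free times. At strong coupling it follows that the Landau--Pekar equations fail at times of order $\alpha^2$ if the electron is not trapped. The electron then obeys a Boltzmann equation instead, and the state becomes orthogonal to every product state. For $\alpha^2\ll t\le\alpha^{2+c}$ the electron diffuses, with an explicit diffusion constant.
\end{abstract}

\section{Introduction}

An electron in a polar crystal interacts with the optical vibrations of the lattice. Fr\"ohlich \cite{F} coupled the electron to a quantized phonon field in order to understand how fast electrons are deflected and slowed down. Two effective theories are attached to his model. In the theory of Landau and Pekar the field is classical and the electron stays in a pure state. In kinetic theory the electron is a classical particle which emits phonons at random, and its phase space density solves a linear Boltzmann equation. The first picture is usually associated with a large coupling constant $\alpha$, the second with a small one.

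Leopold, Rademacher, Schlein and Seiringer \cite{LRSS} justified the Landau--Pekar equations for times $t\ll\alpha^2$, provided the electron starts in the ground state of the potential created by the phonons. Times of order $\alpha^2$ were reached in \cite{LMRSS}. Without the trapping assumption the equations are known to hold only for $t\ll\alpha$ \cite{FG}. The purpose of this paper is to determine what an untrapped electron does on the time scale $\alpha^2$ and beyond. We show that it follows the kinetic picture, although the coupling is strong. The reason is that the vacuum fluctuations of the field have size $\alpha^{-1}$, so that the mean free time is of the same order as the phonon period $\alpha^2$. On longer time scales we prove that the motion is diffusive. Both results follow from one estimate, which holds for all $\alpha$. It also covers fast electrons at fixed coupling, and at weak coupling it describes the entire slowing down of the electron.

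\section{Model and Results}

We use the strong coupling units of \cite{LRSS}. On $L^2(\R^3)\otimes\mathcal F$, with $\mathcal F$ the bosonic Fock space over $L^2(\R^3)$ and $p=-i\nabla_x$, the Fr\"ohlich Hamiltonian is
\begin{equation}
H_\alpha=p^2+\int\frac{dk}{|k|}\big(e^{ik\cdot x}a_k+e^{-ik\cdot x}a_k^*\big)+\mathcal N,
\end{equation}
where $\mathcal N=\int dk\,a_k^*a_k$ and $[a_k,a_{k'}^*]=\alpha^{-2}\delta(k-k')$. We write $\Omega$ for the vacuum and $W(f)=e^{a^*(f)-a(f)}$. Pekar product states are the vectors $\psi\otimes W(\alpha^2\varphi)\Omega$. The Landau--Pekar equations evolve them by
\begin{equation}\label{LP}
i\partial_t\psi_t=h_{\varphi_t}\psi_t,\qquad
i\alpha^2\partial_t\varphi_t(k)=\varphi_t(k)+|k|^{-1}\int dx\,e^{-ik\cdot x}|\psi_t(x)|^2,
\end{equation}
with $h_\varphi=p^2+V_\varphi$ and $V_\varphi(x)=2\Re\int dk\,|k|^{-1}e^{ik\cdot x}\varphi(k)$.

The kinetic description is the Markov process $(X_t,p_t)$ in which $\dot X_t=2p_t$ and the momentum jumps from $p$ to $q$ at the rate
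\begin{equation}\label{rate}
2\pi\alpha^{-2}\,\frac{\delta(q^2-p^2+\alpha^{-2})}{|p-q|^2}\,dq .
\end{equation}
Its law solves the linear Boltzmann equation with this kernel. We write $\E_P$ for the expectation when $(X_0,p_0)=(0,P)$. If the phonon energy in the delta function is dropped, and space and time are measured in units of $\alpha^2$, one obtains the \emph{elastic process} $(\mathsf X_\tau,\mathsf p_\tau)$. Its law solves
\begin{equation}\label{Boltz}
\partial_\tau F+2p\cdot\nabla_XF=\frac{\pi}{|p|}\int_{S^2}\frac{F(X,|p|\om)-F(X,p)}{|\om-\hat p|^2}\,d\om,\qquad \hat p=\frac p{|p|}.
\end{equation}
Here the total jump rate is infinite, and the direction of $\mathsf p_\tau$ is an isotropic L\'evy process of finite variation on the sphere.

We test the electron with the observables $e^{i\xi\cdot x}f(p)$, $f\in C_b^\infty(\R^3)$, which determine its Wigner function. By translation invariance there is a function $m_t$, depending on $\xi$ and $f$, such that
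\begin{equation}\label{mt}
\big\langle e^{-itH_\alpha}\psi'\otimes\Omega,\;e^{i\xi\cdot x}f(p)\,e^{-itH_\alpha}\psi\otimes\Omega\big\rangle=\big\langle\psi',e^{i\xi\cdot x}m_t(p)\psi\big\rangle
\end{equation}
for all $\psi,\psi'$. In terms of the field momentum $P_f$ and the Hamiltonian $H_\alpha(P)$ at total momentum $P$, it equals $\langle e^{-itH_\alpha(P+\xi)}\Omega,f(P-P_f)e^{-itH_\alpha(P)}\Omega\rangle$. In particular it is continuous. The problem has two dimensionless parameters,
\begin{equation}\label{par}
\la=\alpha^{-1}|P|^{-3/2},\qquad \eps=\alpha^{-2}|P|^{-2}.
\end{equation}
The first is the effective coupling. The second is the phonon energy divided by the kinetic energy.

\begin{theorem}\label{thm:kin}
There are universal constants $\kappa,C>0$ and $k_0\in\mathbb N$ with the following property. Let $\alpha>0$ and $P\in\R^3$ be such that $\la\le1$, $\eps\le1$ and
\begin{equation}\label{nonres}
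|1-n\eps|\ge\la^\kappa\quad\text{for all integers }0\le n\le\la^{-3\kappa}.
\end{equation}
Then, for $0\le t\le\alpha^2|P|\la^{-\kappa}$ and $|\xi|\le\alpha^{-2}|P|^{-2}\la^{-\kappa}$,
\begin{equation}\label{main}
\Big|m_t(P)-\E_P\big[e^{i\xi\cdot X_t}f(p_t)\big]\Big|\le C\la^\kappa\norm{f(|P|\,\cdot\,)}_{C^{k_0}} .
\end{equation}
If $\eps\le\la^{9/10}$, the same bound holds with $(X_t,p_t)$ replaced by $(\alpha^2\mathsf X_\tau,\mathsf p_\tau)$, $\tau=t/\alpha^2$.
\end{theorem}

\begin{remark}
The direction of motion is randomized in a time of order $\alpha^2|P|$, and the theorem covers $\la^{-\kappa}$ such times. Condition \eqref{nonres} says that no emission leaves the electron almost at rest. It holds automatically if $\alpha\to\infty$ with $P$ fixed, and if $|P|\to\infty$ with $\alpha$ fixed.
\end{remark}

\begin{remark}
The weak coupling limit is $\alpha\to0$ with $\eps^{-1}\notin\mathbb N$ fixed, so that $\la^2=\alpha\eps^{3/2}$. More generally, suppose that \eqref{nonres} holds and $\eps\ge\la^{\kappa/4}$. The process then makes at most $\la^{-\kappa/4}$ jumps, with mean waiting times at most $\alpha^2|P|\la^{-\kappa/2}$. The theorem therefore follows the electron until its energy has dropped below that of one phonon.
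\end{remark}

We now turn to strong coupling, and to Pekar product states in which the electron is not bound by the field.

\begin{assumption}\label{ass}
The field $\varphi_0\in L^2(\R^3)$ satisfies $|V_{\varphi_0}(x)|+|V_{i\varphi_0}(x)|\le C(1+|x|)^{-2}$. The function $\psi_0\in L^2(\R^3)$ is normalized and orthogonal to all eigenfunctions of $h_{\varphi_0}$.
\end{assumption}

Every Schwartz function $\varphi_0$ is allowed, and for $\varphi_0=0$ every normalized $\psi_0$ is allowed. By asymptotic completeness for short range potentials \cite[Theorem XIII.33]{RS}, the limit $\psi_+=\lim_{t\to\infty}e^{itp^2}e^{-ith_{\varphi_0}}\psi_0$ exists. Let $\Psi_t=e^{-itH_\alpha}\psi_0\otimes W(\alpha^2\varphi_0)\Omega$.

\begin{theorem}\label{thm:strong}
Let Assumption \ref{ass} hold, let $\xi\in\R^3$ and $f\in C_b^\infty(\R^3)$, and put $t=\alpha^2\tau$. The following holds as $\alpha\to\infty$.

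\smallskip\noindent
{\rm(a)} If $\tau>0$ is fixed, then
\begin{equation}
\big\langle\Psi_t,e^{i\xi\cdot x/\alpha^2}f(p)\Psi_t\big\rangle\to\int dP\,|\hat\psi_+(P)|^2\,\E_P\big[e^{i\xi\cdot\mathsf X_\tau}f(\mathsf p_\tau)\big].
\end{equation}
{\rm(b)} If $\tau\to\infty$ and $\tau\le\alpha^{\kappa/800}$, then
\begin{equation}
\big\langle\Psi_t,e^{i\xi\cdot x/(\alpha^2\sqrt\tau)}f(p)\Psi_t\big\rangle\to\int dP\,|\hat\psi_+(P)|^2\,e^{-D(P)\xi^2}\int_{S^2}\frac{d\om}{4\pi}f(|P|\om),
\end{equation}
with the diffusion constant $D(P)=2|P|^3/(3\pi^2)$.

\smallskip\noindent
{\rm(c)} In both cases $\sup|\langle\psi\otimes\Upsilon,\Psi_t\rangle|\to0$, where the supremum is over all unit vectors $\psi\in L^2(\R^3)$ and $\Upsilon\in\mathcal F$.
\end{theorem}

\begin{remark}
By (c), the trace norm distance between the reduced density matrix of the electron and any pure state tends to its maximal value $2$. This applies in particular to the solution of \eqref{LP}. For a trapped electron and small $\tau$, the distance to that solution is $O(\alpha^{-1})$ \cite{LMRSS}. Hence the trapping assumption cannot be dropped at times of order $\alpha^2$, and no correction of the phonon state can compensate for its absence.
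\end{remark}

\begin{remark}
We have not tried to optimize $\kappa$. At strong coupling, \eqref{rate} predicts that the electron loses its energy at times of order $\alpha^4/\log\alpha$. We do not reach these times. Fields with a Coulomb tail are not covered by Assumption \ref{ass}.
\end{remark}

The rigorous study of the strong coupling dynamics began with \cite{FS}. For general Pekar states the Landau--Pekar equations were derived in \cite{FG} for $t\ll\alpha$. Longer times were reached for the Pekar minimizer in \cite{G,M}, and for trapped electrons in \cite{LRSS,LMRSS}, always with the help of a spectral gap. On the spectral side, it was recently shown that the gap above the lowest energy at fixed total momentum closes when the momentum is large \cite{Sch}.

The work closest to Theorem \ref{thm:kin} is that of Erd\H{o}s \cite{E}. He derived the linear Boltzmann equation for an electron weakly coupled to thermal phonons, for a bounded number of mean free times and a smooth, rapidly decaying coupling function. This excludes the function $|k|^{-1}$. Diffusion has been proved for heavy lattice particles with an internal degree of freedom in a thermal field \cite{DF,DK}. For static random potentials with short range correlations, the Boltzmann equation was derived in \cite{Sp,EY} and diffusion in \cite{ESY,He,BDH}. Non-integrable kernels were obtained in \cite{Go} for potentials which decorrelate in time. The Fr\"ohlich field is singular at large and at small momenta, does not decorrelate in time, and does not commute with itself at different times. To our knowledge, neither a Boltzmann equation nor diffusion had been derived for it.

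Our proof does not use a graph expansion. We construct a state in which phonons are only emitted, and in which the electron never leaves an emission towards an earlier phonon. It can then reabsorb only the last phonon, and this gives a scalar self-energy. A Lyapunov function shows that the discarded emissions are rare. Discarding paths which return to their own past is an idea of Kesten and Papanicolaou \cite{KP}. Approximate resolvents built from creation operators and a diagonal self-energy appear in \cite{CGT}, and a priori bounds at a damping slightly above the collision rate are central in \cite{BDH}. We also use a decomposition of the type introduced in \cite{FL}, spectral averaging as in \cite{CH}, and Morawetz multipliers.

\section{Preliminaries}

\subsection{Units and conventions}

In Sections 3 and 4 we measure lengths in units of $|P|^{-1}$ and times in units of $|P|^{-2}$, and we use the standard commutation relations. Then $|P|=1$ and
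\[
H=p^2+\eps N+\la(a+a^*),\qquad a=\int dk\,|k|^{-1}e^{ik\cdot x}a_k,
\]
where $N$ is the number of phonons. The macroscopic variables are $\tau=\la^2t$ and $X=\la^2x$, and the observable is written as $e^{i\xi\cdot X}f(p)$, with $\norm f_{C^{k_0}}\le1$. In the time $\tau$, the rate \eqref{rate} is $2\pi|p-q|^{-2}\delta(q^2-p^2+\eps)dq$. For $0<\kappa\le\kappa_0\le1/50$ we set
\begin{equation}
T=\la^{-\kappa},\quad \eta=\la^2/T,\quad M=\lceil T^2\rceil,\quad\beta=\la^{\kappa_0},\quad r_1=\la^{-3/2},\quad E_n=1-n\eps .
\end{equation}
We have to treat $\tau,|\xi|\le T$, and we know that $|E_n|\ge1/T$ for $n\le T^3$. We may assume that $\la$ is small, depending on $\kappa$ and $\kappa_0$. Throughout, $\psi$ is normalized and $\hat\psi$ is supported in the shell $|p^2-1|\le\la^{3/2}$.

We write $A\lesssim A'$ if $A\le T^CA'$. This absorbs constants and powers of $\log(1/\la)$. The letter $\ee$ denotes any quantity bounded in norm by $\la^c\beta^{-C}$. The exponents $c,C>0$ are universal, and in particular independent of $\kappa$ and $\kappa_0$. Finitely many of them occur, and we fix $\kappa_0$ so small that each $\ee$ is at most $\beta$. The exponent $\kappa$ is chosen last. Bounds stated as $O(\la^\infty)$ are needed only to a fixed finite order, which determines $k_0$.

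\subsection{The soft phonons}

Fix a real radial $g\in C_c^\infty(\R^3)$, supported in the unit ball, such that $\hat g(k)=\int e^{-ik\cdot x}g(x)dx$ satisfies $\int_0^\infty r\hat g(rk)^2dr=|k|^{-2}$. Multiplication by $|k|\sqrt r\,\hat g(rk)$ is an isometry from $L^2(dk)$ to $L^2(dr\,dk)$. Its second quantization intertwines $H$ with the Hamiltonian in which the phonons carry an additional label $r>0$ and the coupling function is $\sqrt r\,\hat g(rk)e^{-ik\cdot x}$. We work with the latter. In terms of the phonon position $y$ the coupling function is $v_r(x-y)$, with $v_r=(2\pi)^{3/2}r^{-5/2}g(\cdot/r)$. Thus a phonon $(r,y)$ does not move, and it interacts with the electron only if $|x-y|\le r$. We have $\norm{v_r}_2^2=Cr^{-2}$ and, for operators $A$ which do not depend on $y$,
\begin{equation}\label{avg}
\int dy\,v_r(x-y)\,A\,v_r(x-y)=\int dk\,r\hat g(rk)^2\,e^{ik\cdot x}Ae^{-ik\cdot x}.
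\end{equation}
Let $\ell$ be the operator which multiplies an $n$-phonon wave function by $v_r(x-y)$, with $(r,y)$ a new, last variable. Then $a^*=\sqrt{n+1}\,\mathrm{Sym}\,\ell$, where Sym denotes symmetrization. By \eqref{avg} and the rearrangement inequality,
\begin{equation}\label{form}
\norm{(p^2+\mu)^{-1/2}\ell}^2\le\int\frac{dk}{k^2(k^2+\mu)}=C\mu^{-1/2}.
\end{equation}
Hence all Hamiltonians below are defined as forms on the form domain of $p^2+N$.

The phonons with $r>r_1$ hardly change the momentum of the electron. We absorb them into an internal degree of freedom.

\begin{lemma}\label{lem:soft}
There are a Hilbert space $\mathcal K$, a unit vector $\Omega_s\in\mathcal K$ and self-adjoint operators $B=(B_1,B_2,B_3)$ and $B_0$ on $\mathcal K$, with
\[
\norm{B_j}\le\la^{4/5}\ \ (j=1,2,3),\quad\norm{B_0}\le\la^{1/4},\quad B\Omega_s=0,\quad\norm{B_0\Omega_s}\le\la^{3/2},
\]
such that the following holds. Keep only the phonons with $r\le r_1$, replace $p^2$ by
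\[
\hh(p)=p^2-2p\cdot B+B_0,
\]
and replace $\psi\otimes\Omega$ by $\Psi_0=\psi\otimes\Omega_s\otimes\Omega$. Then the expectation of $e^{i\xi\cdot X}f(p)$ at times $0\le t\le1/\eta$ changes by $O(\la^{1/4})$.
\end{lemma}

\begin{proof}
Let $a_s$ be the part of $a$ with $r>r_1$. Its coupling function $v_s$ satisfies $\norm{|k|^jv_s}_2\le C_jr_1^{-j-1/2}$.

Suppose first that $\eps\le\la^{9/10}$. The part of $v_s$ with $|k|>\la^{7/5}$ has norm $O(\la^\infty)$. By Duhamel's formula we may drop it, and the corresponding modes then stay in the vacuum. Let $N_s$ and $B$ be the number and the total momentum of the remaining soft phonons. In the Dyson series with respect to $\la(a_s+a_s^*)$, the term of order $j$ is bounded by $(C\la^{-1/4-\kappa})^j/\sqrt{j!}$. The sum over $j>\la^{-3/5}$ is $O(\la^\infty)$. We may therefore compress the Hamiltonian to the subspace $\mathcal K=\{N_s\le\la^{-3/5}\}$ of the soft Fock space. Conjugation with $e^{ix\cdot B}$ now removes the $x$-dependence of $a_s$ and replaces $p$ by $p-B$. It leaves the initial state unchanged and changes $f(p)$ by $O(\la^{4/5})$. We obtain $\hh(p)$, with $B_0$ the compression of $B^2+\eps N_s+\la(a_s+a_s^*)$. This operator has norm at most $C\la^{3/10}$, and $\norm{B_0\Omega_s}\le C\la^{7/4}$.

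If $\eps>\la^{9/10}$ we take $\mathcal K=\mathbb C$ and $\hh(p)=p^2$. Let $\Psi_t'$ be the evolution without the soft coupling. Energy conservation and \eqref{form} give $\norm{p\Psi_t'}\le C$. The vector $(1-\la\eps^{-1}a_s^*)\Psi_t'$ differs from $\Psi_t'$ by $O(\la^{3/4})$. Applying $H-i\partial_t$ to it gives
\[
-\la\eps^{-1}\big([p^2,a_s^*]+\la(a_s+a_s^*)a_s^*\big)\Psi_t'=O(\la^{1/10+9/4}).
\]
Integration over $t\le\la^{-2-\kappa}$ proves the claim.
\end{proof}

Until the end of Section 4, $H=H_0+\la(a+a^*)$ with $H_0=\hh(p)+\eps N$ is this reduced Hamiltonian, and $\Psi_t=e^{-itH}\Psi_0$.

\subsection{Resolvent bounds}

The next two lemmas hold for every $\kappa\le\kappa_0$. They also hold for the original Hamiltonian, that is, for $\hh(p)=p^2$ and without the restriction $r\le r_1$.

\begin{lemma}\label{lem:smooth}
Let $E\le2$, $\mu\ge\la^2$ and $|E|+\mu\ge1/(2T)$, and put $Q(q)=(|\hh(q)-E|+\mu)^{-1}$. Then, uniformly in $p$,
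\begin{gather}
\int\frac{Q(q)}{|p-q|^2}dq\lesssim1,\label{sm1}\\
\int\min\{\beta^2,|p-q|^{-2}\}Q(q)\,dq+\int_{|q|\notin[\beta,1/\beta]}\frac{Q(q)}{|p-q|^2}dq\lesssim\beta.\label{sm2}
\end{gather}
\end{lemma}

\begin{proof}
Outside the annulus $1/(8T)\le q^2\le4$ we have $Q(q)\lesssim(1+q^2)^{-1}$, and there the bounds follow by rearrangement. We cover the annulus by $\lesssim1$ cubes of side $2l$, $l=c/\sqrt T$, on each of which $e\cdot q\ge4l$ for some coordinate direction $e$. For $q$ in the cube and complex $s$ with $|s|\le2l$ and $\Im s\ge0$,
\[
\Im\hh(q+se)=2\,\Im s\,(e\cdot q+\Re s-e\cdot B)\ge l\,\Im s .
\]
Hence, for $\nu>0$, the function $(4l^2-s^2)(\hh(q+se)-E+i\nu)^{-1}$ is analytic in this half disc and bounded by $4$ on its arc. We integrate it over $[-2l,2l]$, deform the contour and take imaginary parts. This gives
\[
\int_{-l}^l\frac{\nu\,ds}{(\hh(q+se)-E)^2+\nu^2}\le\frac Cl .
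\]
Since $(|z|+\mu)^{-1}\le C+C\int_{\la^2}^1(z^2+\nu^2)^{-1}d\nu$ for real $z$, we get $\int_{-l}^lQ(q+se)ds\lesssim1$. The region $|p-q|\le\la^2$ contributes at most $4\pi$ to \eqref{sm1}. Elsewhere we bound $|p-q|^{-2}$ by $\min\{\la^{-4},|p_\perp-q_\perp|^{-2}\}$, where $\perp$ denotes the components orthogonal to $e$. The remaining two-dimensional integral is $O(\log(1/\la))$. For \eqref{sm2} we bound the weight by $\beta^2$.
\end{proof}

With a damping slightly larger than $\la^2$, the interaction becomes a small perturbation. Let $\varpi=2^{(N-M)_+}$.

\begin{lemma}\label{lem:corr}
There is $\gamma_0$ with $\la^2\le\gamma_0\lesssim\la^2$ such that the following holds for $\gamma\ge\gamma_0$ and $|E-1|\le\la^{1/4}$. With $\Lambda=|H_0-E|+\gamma\varpi$, the equation $(H-E-i\gamma\varpi)\tilde u=F$ has a solution in the form sense with
\begin{equation}\label{corr}
\norm{\Lambda^{1/2}\varpi\tilde u}\le3\norm{\Lambda^{-1/2}\varpi F}.
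\end{equation}
Moreover, for all $t\in\R$,
\begin{equation}\label{short}
\norm{(e^{-it(H-1)}-1)\Psi_0}\lesssim\la\gamma^{-1/2}(1+\gamma|t|)+|t|\norm{(H_0-1)\Psi_0}.
\end{equation}
\end{lemma}

\begin{proof}
In the $n$-phonon sector either $n\le T^3$ and $|E-n\eps|\ge1/(2T)$, or $\gamma\varpi\ge1$. Thus \eqref{avg} and \eqref{sm1} give $\norm{\Lambda^{-1/2}\ell}\lesssim1$. Since $N+1\le(M+1)\varpi$, it follows that $\norm{\Lambda^{-1/2}a^*\Lambda^{-1/2}}\lesssim\gamma^{-1/2}$. Conjugation with $\varpi$ costs at most a factor $2$. We can therefore choose $\gamma_0$ such that
\[
\norm{\Lambda^{-1/2}\varpi\la(a+a^*)\varpi^{-1}\Lambda^{-1/2}}\le1/4 .
\]
As $\norm{\Lambda(H_0-E-i\gamma\varpi)^{-1}}\le\sqrt2$, the Neumann series converges and gives \eqref{corr}. Now take $E=1$ and $F=-\la a^*\Psi_0$. Then $\norm{\varpi\tilde u}\lesssim\la\gamma^{-1/2}$ and $(H-1)(\Psi_0+\tilde u)=(H_0-1)\Psi_0+i\gamma\varpi\tilde u$. This implies \eqref{short}.
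\end{proof}

\subsection{Symbols}

For $F\in C_b^\infty(\R^6)$ let $\Op(F)$ be the Weyl quantization of $F(\la^2x,p)$. By the Calder\'on--Vaillancourt theorem, the composition formula and the sharp G\aa rding inequality \cite[Chapter 4]{Z}, there is a universal $j$ such that
\begin{equation}\label{calc}
\begin{gathered}
\norm{\Op(F)}\le C\norm F_{C^j},\qquad \Op(F)\ge-C\la^2\norm F_{C^j}\ \text{ if }F\ge0,\\
\norm{\Op(F)\Op(F')-\Op(FF')}\le C\la^2\norm F_{C^j}\norm{F'}_{C^j}.
\end{gathered}
\end{equation}
Our symbols may depend on time and on the macroscopic phonon positions $Z_i=\la^2y_i$. We call $F$ \emph{admissible} if its derivatives of order $j$ in $(X,p,Z)$ are bounded by $C_j\beta^{-C(1+j)}$ for every $j$. We call it \emph{localized} if, in addition, it is supported in $\beta/2\le|p|\le2/\beta$. For localized $F$, integration by parts bounds the kernel of $\Op(F)$ by $C_j\beta^{-C}(1+\beta^C|x-x'|)^{-j}$. Schur's test then gives, with $R_0=\beta^{-C}$,
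\begin{align}
1_{|x-y|\le r}\,\Op(F)\,1_{|x-y|>r+R_0}&=O(\la^\infty),\label{local}\\
1_{|x-y|\le2r_1}\big(\Op(F)-F(\la^2y,p)\big)&=\ee .\label{freeze}
\end{align}
For \eqref{freeze} we used the same kernel bound for $\nabla_XF$, and $\la^2r_1=\la^{1/2}$.

\section{Derivation of the Boltzmann equation}

\subsection{The outgoing state}

In this section vectors are square integrable functions of $t\in\R$. Norms and scalar products include the time integral, unless a time is displayed. We put $E=i\partial_t$ and
\[
\DD=H_0-E,\qquad\norm u_\pm=\norm{(1+\la^{-2}|\DD|)^{\pm1/2}u}.
\]
The states constructed below have frequencies in $I=\{|E-1|\le\la^{1/4}\}$. For such vectors
\begin{equation}\label{norms}
\sup_t\norm{u(t)}\lesssim\la\norm u_+,\qquad\norm{\ell u}_-\lesssim\la\norm u,\qquad\norm{\ell^*u}\lesssim\la\norm u_+ ,
\end{equation}
where the last two bounds refer to sectors with at most $M+2$ phonons. The first bound follows from Fourier inversion and the Cauchy--Schwarz inequality, because $\int_I(1+\la^{-2}|H_0-E|)^{-1}dE\lesssim\la^2$. The second is \eqref{avg} combined with \eqref{sm1}, and the third is its dual.

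\paragraph{Allowed emissions.}
For $z\in\R^3$ and $\om\in S^2$ define
\[
e(z)=\frac{(1-\beta^2)z}{\sqrt{z^2+\beta^4}},\qquad w_1(z,\om)=(1-\om\cdot e(z))^{-1/2},\qquad w_0(z)=\frac{\beta^2}{(z^2+\beta^2)^{3/2}} .
\]
For $n$ phonons at the macroscopic positions $Z=(Z_1,\dots,Z_n)$ let
\[
G_n(X,\om;Z)=\sum_{j=1}^n\big(w_1(Z_j-X,\om)+w_0(Z_j-X)\big).
\]
This function is large if a phonon lies close to $X$, or close to the ray from $X$ in the direction $\om$. Fix a smooth $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\chr(p)\in[0,1]$ be the square of a radial localized symbol, with $\chr=1$ for $\beta\le|p|\le1/\beta$. We put
\begin{equation}\label{chi}
\chg=\chi_0\big(\beta^{1/2}G_n(X,\hat p;Z)\big),\qquad\chi=\chr\chg,\qquad\text{so that}\quad1-\chg^2\le\beta^{1/2}G_n .
\end{equation}
The symbol $\chi$ is localized. On its support each $z=Z_j-X$ has $w_0,w_1\le2\beta^{-1/2}$. Hence $|z|\ge\beta$, $|e(z)-\hat z|\le2\beta^2$ and $1-\hat p\cdot\hat z\ge\beta/8$. It follows that
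\begin{equation}\label{cone}
|z|\ge\beta,\qquad|z-s\hat p|\ge\tfrac14\beta^{1/2}(|z|+s)\quad\text{for all }s\ge0 .
\end{equation}

For a symbol $m(X,p;Z)$ we denote by $[m]$ the Fourier multiplier $m(\la^2y,p;Z)$, where $y$ is the position of the last phonon and $Z$ refers to the others. It commutes with $\DD$. Let $n_*$ be the largest $n\le M$ with $E_n>0$, and let $\ell_\beta=1_{r>\beta}\,\ell$. The modified creation operator is
\begin{equation}
b^*=\sqrt{n+1}\,\mathrm{Sym}\,[\chi]\,\ell_\beta
\end{equation}
on the sectors with $n\le n_*$, and $b^*=0$ on the others.

\paragraph{The self-energy.}
Let $S(k)=\int_\beta^{r_1}r\hat g(rk)^2dr$. Then, for all $j$,
\begin{equation}\label{S}
S(k)\le\frac{C}{k^2+r_1^{-2}},\qquad 0\le\frac1{k^2}-S(k)\le C\beta^2+\frac{C_j}{k^2(1+r_1|k|)^{j}} .
\end{equation}
Let $L=\beta^{-C_*}$ with a large universal $C_*$. For localized $m$ and $\mu\ge0$ we define
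\begin{equation}\label{Sigma}
\Sigma_\mu m(X,p)=i\int_\beta^{r_1}\!dr\int_0^{Lr}\!ds\int dk\,r\hat g(rk)^2\,m(X,p-k)\,e^{-is(k^2-2k\cdot p+\eps-i\mu)} .
\end{equation}
This symbol is admissible, because $s|k|\le Lr|k|$ and $\int_\beta^{r_1}dr\int_0^{Lr}ds\,r^{-2}\le\beta^{-C}$. Each integration by parts in $q=p-k$ gains a factor $\beta^{-C}r/s$. Extending the $s$-integral to infinity therefore shows that
\begin{equation}\label{Sigma2}
\Sigma_\mu m(X,p)=\int\frac{S(p-q)\,m(X,q)}{q^2-p^2+\eps-i\mu}\,dq+O(\la^\infty),
\end{equation}
where the boundary value is meant if $\mu=0$.

Write $p_n=\sqrt{E_n}$. For $n\le n_*$ let $\theta_n$ be the integral in \eqref{Sigma2} for $m=\chr$, $\mu=0$ and $|p|=p_n$. For $n>n_*$ let $\theta_n=0$. Since $\Sigma_0\chr-\Sigma_{\la^2}\chr=\ee$ by \eqref{Sigma}, the bound \eqref{sm1} gives $|\theta_n|\lesssim1$. We also define
\begin{equation}
K_nF(\om)=2\pi\int S(p_n\om-q)\,\delta(q^2-E_{n+1})F(q)\,dq,\qquad\Gamma_n=K_n1=2\,\Im\theta_n .
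\end{equation}
If $E_{n+1}<0$ then $K_n=0$. Otherwise $p_nK_n$ has the kernel $\pi p_np_{n+1}S(k)$ on $S^2$, where
\begin{equation}\label{kk}
k^2=p_np_{n+1}|\om-\om'|^2+(p_n-p_{n+1})^2 .
\end{equation}
By \eqref{S}, this kernel satisfies the hypotheses of Lemma \ref{lem:sphere} with a universal constant $C_0$ and with $d=(p_n-p_{n+1}+C/r_1)/\sqrt{p_np_{n+1}}$. In particular $\Gamma_n\le CT^{1/2}\log(1/\la)$.

Put $\zeta_n=i\eta+\la^2\theta_n$, and let $R=(\DD-\zeta_n)^{-1}$ on the $n$-phonon sector. Since $\Im\zeta_n\ge\eta$ and $|\zeta_n|\lesssim\la^2$,
\begin{equation}\label{R}
\norm{Ru}_+\lesssim\la^{-2}\norm u_- .
\end{equation}

\paragraph{The ansatz.}
Let $\vartheta_0$ have integral one and a Fourier transform in $C_c^\infty(-1,1)$, and put $\vartheta(t)=\la^{1/4}\vartheta_0(\la^{1/4}t+\la^{-1/4})$. The source $\mathfrak s(t)=-i\vartheta(t)e^{-it}\Psi_0$ has frequencies in $I$ and acts shortly before time zero. We define
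\begin{equation}\label{ansatz}
u_0=R\,\mathfrak s,\qquad u_{n+1}=-\la Rb^*u_n,\qquad u=\sum_{n=0}^{n_*+1}u_n .
\end{equation}

\subsection{Reabsorption}

The first lemma says that only the last phonon can be absorbed.

\begin{lemma}\label{lem:exch}
Let $A=\Op(F)$, with $F$ localized and symmetric in $n+1$ phonon positions. On the sector with $n\le n_*$ phonons,
\[
aRb^*=\ell_\beta^*R[\chi]\ell_\beta+O(\la^\infty),\qquad bARb^*=\ell_\beta^*[\chi]AR[\chi]\ell_\beta+O(\la^\infty).
\]
The second identity also holds for $A=1$.
\end{lemma}

\begin{proof}
On functions which are symmetric in the first $n$ phonons we have $(n+1)\mathrm{Sym}=1+\sum_{j\le n}\pi_j$, where $\pi_j$ exchanges the $j$-th phonon with the last one. The identity operator gives the main terms. In the term with $\pi_j$, a phonon is emitted at $y$ and the earlier phonon at $y_j$ is absorbed. By \eqref{form}, \eqref{local} and the support of $v_r$, it is enough to show that
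\[
R\,[\chi]\,1_{|x-y|\le r_1}:L^2\to H^1(|x-y_j|\le2r_1)
\]
has norm $O(\la^\infty)$, uniformly in the phonon variables. Write $R=i\int_0^\infty e^{-is(\DD-\zeta_{n+1})}ds$. Up to a phase and a shift of time, $e^{-is\DD}$ equals $e^{-is\hh(p)}$. If $|x-y_j|\le2r_1$ and $|x'-y|\le r_1$, then \eqref{cone} gives
\[
|x-x'|\ge\tfrac12\beta\la^{-2},\qquad|x-x'-2sp|\ge\beta^2(|x-x'|+s)
\]
on the support of $[\chi]$. By Lemma \ref{lem:phase}, the kernel of $e^{-is\hh(p)}[\chi]$ and its gradient are $O(\la^\infty)$ at $(x,x')$. The integrations over $x$, $x'$ and $s$ cost only powers of $\la$.
\end{proof}

The second lemma evaluates the main terms.

\begin{lemma}\label{lem:markov}
Let $m(X,p;Z)$ be localized, and let $F(X,p;Z,Z_{n+1})$ be localized or equal to $1$. Put $\tilde m=m^2F|_{Z_{n+1}=X}$. Suppose that $\zeta=i\mu$ with $\mu\ge\la^2$, or that $\zeta=\zeta_{n+1}$ and $\mu=0$. Then, for every $n$-phonon vector $u'$,
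\[
\norm{\ell_\beta^*[m]\Op(F)(\DD-\zeta)^{-1}[m]\ell_\beta u'-\Op(\Sigma_\mu\tilde m)u'}\le\ee\norm{u'}_+ .
\]
\end{lemma}

\begin{proof}
The first operator equals
\[
i\int_\beta^{r_1}dr\int_0^\infty ds\,e^{is\zeta}\int dy\;v_r(x-y)[m]\Op(F)e^{-is\DD}[m]v_r(x-y).
\]
By \eqref{local}, the kernel of $e^{-is\hh(p)}[m]$ is needed only for $|x-x'|\le2r+2R_0$. If $s\ge Lr$, this distance is at most $\beta s/2$, whereas $|2sp|\ge\beta s$. By Lemma \ref{lem:phase}, these times contribute $O(\la^\infty)$.

For $s\le Lr$ we use \eqref{local} and \eqref{freeze} to replace $\Op(F)$ by its symbol at $X=\la^2y$. The three multipliers then combine to $[\tilde m]$. We move this multiplier next to the left factor $v_r(x-y)$, and use \eqref{freeze} again to replace it by $\Op(\tilde m)$. For fixed $r$ and $s$ the error is at most $\ee\norm{v_r}_2^2$, so the total error is $\ee$. The operator between the two factors $v_r$ no longer depends on $y$. By \eqref{avg}, the $y$-integral equals
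\[
\int dk\,r\hat g(rk)^2\,\Op\big(\tilde m(X,p-k)\big)\,e^{-is(k^2-2k\cdot p+\eps)}\,e^{-is(\DD+2k\cdot B)},
\]
where $\DD$ now acts on the $n$-phonon sector. We have
\[
\norm{(e^{-is(\DD+2k\cdot B)}-1)u'}\le Cs|k|\la^{4/5}\norm{u'}+\sqrt{2s}\,\la\norm{u'}_+\le\ee\,(1+r|k|)\norm{u'}_+,
\]
and $|e^{is\zeta}-e^{-s\mu}|\le\ee$. Finally we compose the two remaining factors by \eqref{calc}. The error is $\ee$ times a power of $1+r|k|$, which is controlled by $\hat g(rk)^2$. What is left is $\Op(\Sigma_\mu\tilde m)$.
\end{proof}

Only the values of a symbol on the energy shell matter. To see this, let $n\le n_*$ and $d_n(p)=(p^2-E_n)/(1+p^2)$. For frequencies in $I$ we have $d_n(p)=(1+p^2)^{-1}\DD+O(\la^{1/4})$ and $|\DD|\le C(1+p^2)$. Hence $\norm{d_n(p)u_n}\le C\la^{1/4}\norm{u_n}_+$. An admissible symbol which vanishes for $|p|=p_n$ is $d_n$ times an admissible symbol. By \eqref{calc},
\begin{equation}\label{shell}
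\begin{aligned}
\norm{\Op(F)u_n}&\le\ee\norm{u_n}_+&&\text{if }F=0\text{ for }|p|=p_n,\\
\langle u_n,\Op(F)u_n\rangle&\ge-\ee\norm{u_n}_+^2&&\text{if $F$ is real and }F\ge0\text{ for }|p|=p_n.
\end{aligned}
\end{equation}
Here $F$ may depend measurably on time. A function of $\om$ will be identified with the symbol obtained by setting $\om=\hat p$ and multiplying by $\chr$.

\subsection{The balance equation}

\begin{lemma}\label{lem:mass}
We have $\norm{u_n}_+\lesssim\la^{-1}$ for all $n$, and $\la\norm{u_{n_*+1}}\le\ee$. If $n_*=M$, then also $\la\norm{u_{n_*}}\le\ee$.
\end{lemma}

\begin{proof}
Let $J_n=\Im\zeta_n\norm{u_n}^2$. Young's inequality gives $J_0\le\norm\vartheta_1^2/2\le C$. The dual of the first bound in \eqref{norms} gives $\norm{\mathfrak s}_-\lesssim\la$, so that $\norm{u_0}_+\lesssim\la^{-1}$. Suppose that $n\le n_*$ and $J_j\le J_0+1$ for $j\le n$. Then $\norm{u_j}\lesssim\la^{-1}$, and \eqref{norms} and \eqref{R} give $\norm{u_{j+1}}_+\lesssim\la^{-1}$ for $j\le n$, uniformly in $n$. By Lemmas \ref{lem:exch} and \ref{lem:markov}, \eqref{Sigma2} and \eqref{shell},
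\begin{align*}
J_{n+1}&=\la^2\,\Im\langle u_n,bRb^*u_n\rangle=\la^2\big\langle u_n,\Op\big(\Im\Sigma_0(\chi^2)\big)u_n\big\rangle+\ee\\
&\le\tfrac12\la^2\Gamma_n\norm{u_n}^2+\ee=\frac{T\Gamma_n}{2+T\Gamma_n}J_n+\ee .
\end{align*}
The fraction is at most $1-T^{-7/4}$. The induction therefore continues and gives $J_n\le J_0(1-T^{-7/4})^n+\ee$. In particular $J_n\le\ee$ for $n\ge M$. If $n_*<M$, then $\Gamma_{n_*}=0$ and again $J_{n_*+1}\le\ee$.
\end{proof}

For a family $F=(F_n)$ of symbols we write
\[
\langle F\rangle_\tau=\sum_{n\le n_*}\big\langle u_n(t),\Op(F_n(\tau))u_n(t)\big\rangle,\qquad t=\tau/\la^2 .
\]
Note that $\int d\tau\norm{u(t)}^2=\la^2\norm u^2\lesssim1$.

\begin{lemma}\label{lem:bal}
For $n\le n_*+1$ let $F_n(\tau,X,p;Z)$ be localized and symmetric in $Z$, with $\partial_\tau F_n$ localized for $n\le n_*$. Then
\begin{equation}\label{bal}
\frac d{d\tau}\langle F\rangle_\tau=\Big\langle\Big(\partial_\tau+2p\cdot\nabla_X-\frac2T-\Gamma_n\Big)F_n+K_n\big(\chi^2F_{n+1}|_{Z_{n+1}=X}\big)\Big\rangle_\tau
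\end{equation}
up to an error of size $\ee$ in $L^1([0,\infty),d\tau)$. If $F_0=0$, this holds in $L^1(\R,d\tau)$.
\end{lemma}

\begin{proof}
By \eqref{ansatz}, $i\partial_tu_{n+1}=(H_0-\zeta_{n+1})u_{n+1}+\la b^*u_n$. With $A=\Op(F_{n+1})$ we therefore have, at each time,
\begin{align*}
\frac d{dt}\langle u_{n+1},Au_{n+1}\rangle={}&\big\langle u_{n+1},(\partial_tA+i[\hh(p),A]-2\,\Im\zeta_{n+1}A)u_{n+1}\big\rangle\\
&-i\la^2\langle u_n,bARb^*u_n\rangle+i\la^2\langle bA^*Rb^*u_n,u_n\rangle .
\end{align*}
The commutator equals $\la^2\Op(2p\cdot\nabla_XF_{n+1})-2\la^2B\cdot\Op(\nabla_XF_{n+1})$, and its second part is $\la^2\ee$. Let $\tilde m=\chi^2F_{n+1}|_{Z_{n+1}=X}$. By Lemmas \ref{lem:exch} and \ref{lem:markov}, the last line is $\la^2$ times the expectation in $u_n$ of the symbol $-i\big(\Sigma_0\tilde m-\overline{\Sigma_0\overline{\tilde m}}\big)$, up to an error whose time integral is at most $\la^2\ee\norm{u_n}_+^2\le\ee$. By \eqref{Sigma2}, this symbol equals $K_n\tilde m+O(\la^\infty)$ on the shell, and \eqref{shell} applies.

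For $u_0$ the last line is replaced by a source term, which is $O(\la^\infty)$ for $t\ge0$. Summing over the sectors gives \eqref{bal}, except for the term with $K_{n_*}$. This term vanishes if $n_*<M$, and it is $\ee$ by Lemma \ref{lem:mass} if $n_*=M$.
\end{proof}

\subsection{The discarded emissions}

We now show that the electron rarely heads towards one of its phonons.

\begin{lemma}\label{lem:lyap}
We have $\int_\R\langle G\rangle_\tau\,d\tau\lesssim1$.
\end{lemma}

\begin{proof}
Let $w=w_1+w_2$ with $w_2(z,\om)=1+\om\cdot z/\sqrt{z^2+\beta^2}\ge0$. Differentiation shows that $\om\cdot\nabla_zw_1\ge0$ and $\om\cdot\nabla_zw_2\ge w_0$. We apply Lemma \ref{lem:bal} to $F_n=\sum_jw(Z_j-X,\om)$. On the shell,
\[
\Big(\frac2T-2p\cdot\nabla_X\Big)F_n\ge\frac2T\,G_n .
\]
A new phonon adds $w(0,\om)=2$ to $F_n$. Since $0\le\chi\le1$ and $F_n\ge0$,
\[
K_n\big(\chi^2(F_n+2)\big)-\Gamma_nF_n\le2\Gamma_n+\sum_{j}(K_n-\Gamma_n)w(Z_j-X,\cdot)\lesssim1 .
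\]
Here we used Lemma \ref{lem:sphere} for $w_1$, and that $w_2$ is $1$-Lipschitz in $\om$. We integrate \eqref{bal} over $\R$. The left side gives zero, and the claim follows from \eqref{shell} and Lemma \ref{lem:mass}.
\end{proof}

As $w_1\ge2^{-1/2}$, Lemma \ref{lem:sphere} also shows that
\begin{equation}\label{KG}
K_nG_n\lesssim G_n,\qquad\int_{S^2}\frac{G_n(X,\om';Z)}{|\om-\om'|^2+r_1^{-2}}d\om'\lesssim G_n(X,\om;Z).
\end{equation}

\begin{lemma}\label{lem:bad}
We have $\norm{(a^*-b^*)u}_-\lesssim\beta^{1/4}$ and $\norm{(a+\la\theta_N)u}\lesssim\beta^{1/4}$.
\end{lemma}

\begin{proof}
Let $n\le n_*$ and $m=\chr(1-\chg)$. We first show that
\begin{equation}\label{geo}
\norm{[m]\ell_\beta u_n}_-^2\lesssim\beta^{1/2}.
\end{equation}
On this vector $|\DD|\le C\beta^{-2}$, and hence $(\la^2+|\DD|)^{-1}\le5\int_{\la^2}^{\beta^{-3}}\Im(\DD-i\mu)^{-1}\frac{d\mu}\mu$. By Lemma \ref{lem:markov}, the left side of \eqref{geo} is at most
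\[
5\la^2\langle u_n,\Op(F)u_n\rangle+\ee,\qquad F=\int_{\la^2}^{\beta^{-3}}\Im\Sigma_\mu(m^2)\,\frac{d\mu}\mu .
\]
For $|p|=p_n$ we have $S(p-q)\lesssim(1+q^2)^{-1}(|\hat p-\hat q|^2+r_1^{-2})^{-1}$ by \eqref{S}. Using \eqref{Sigma2} and \eqref{chi}, then integrating over $|q|$ and applying \eqref{KG}, we obtain on the shell
\[
F\le C\beta^{1/2}\int\frac{S(p-q)\,G_n(X,\hat q;Z)}{|q^2-E_{n+1}|+\la^2}dq+O(\la^\infty)\lesssim\beta^{1/2}G_n(X,\hat p;Z)+O(\la^\infty).
\]
Now \eqref{geo} follows from \eqref{shell} and Lemma \ref{lem:lyap}.

Next we decompose
\[
\ell-[\chi]\ell_\beta=1_{r\le\beta}\,\ell+(1-\chr)\ell_\beta+[m]\ell_\beta .
\]
Applied to $u_n$, the first two terms satisfy $\norm{\cdot}_-^2\lesssim\beta\la^2\norm{u_n}^2\lesssim\beta$, by \eqref{avg} and \eqref{sm2}. Moreover $\norm{a^*u_{n_*+1}}_-\le\ee$ by \eqref{norms} and Lemma \ref{lem:mass}. This proves the first bound.

For the second one, Lemma \ref{lem:exch} gives
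\[
au_{n+1}=-\la\,\ell_\beta^*R\chr\ell_\beta u_n+\la\,\ell_\beta^*R[m]\ell_\beta u_n+O(\la^\infty).
\]
The first term is $-\la\theta_nu_n+\ee$, by Lemma \ref{lem:markov} for the symbol $\chr^{1/2}$, \eqref{Sigma2} and \eqref{shell}. The second term has norm $\lesssim\beta^{1/4}$ by \eqref{norms}, \eqref{R} and \eqref{geo}. Since $\theta_{n_*+1}=0$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:kin}}

\paragraph{Approximation in norm.}
We claim that
\begin{equation}\label{approx}
\sup_{0\le t\le1/\eta}\norm{\Psi_t-e^{\eta t}u(t)}\lesssim\beta^{1/4}.
\end{equation}
For each frequency in $I$, let $\tilde u$ be the solution from Lemma \ref{lem:corr} with $\gamma=\gamma_0$ and $F=-\la(a^*-b^*)u$. Then $\norm{\Lambda^{1/2}\varpi\tilde u}\lesssim\beta^{1/4}$ by Lemma \ref{lem:bad}, and hence $\sup_t\norm{\tilde u(t)}\lesssim\beta^{1/4}$ by \eqref{norms}. From \eqref{ansatz} we get
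\[
(H-E-i\eta)(u+\tilde u)=\mathfrak s+\mathfrak r,\qquad\mathfrak r=\la(a+\la\theta_N)u+i\gamma_0\varpi\tilde u,
\]
and $\norm{\mathfrak r}\lesssim\la\beta^{1/4}$. Therefore
\[
(u+\tilde u)(t)=i\int_{-\infty}^te^{-i(t-t')(H-i\eta)}\big(\mathfrak s(t')+\mathfrak r(t')\big)dt' .
\]
The contribution of $\mathfrak r$ is at most $(2\eta)^{-1/2}\norm{\mathfrak r}\lesssim\beta^{1/4}$. The contribution of $\mathfrak s$ is
\[
e^{-\eta t}e^{-itH}\int_{-\infty}^t\vartheta(t')e^{\eta t'}e^{it'(H-1)}\Psi_0\,dt'=e^{-\eta t}\Psi_t+\ee .
\]
Here we used \eqref{short} with $\gamma=\la$, the bound $\norm{(H_0-1)\Psi_0}\le2\la^{3/2}$, and the concentration of $\vartheta$ near $t'=-\la^{-1/2}$. This proves \eqref{approx}.

\paragraph{The test functions.}
Let $K_n^0$ and $\Gamma_n^0$ be defined like $K_n$ and $\Gamma_n$, with $|k|^{-2}$ in place of $S(k)$. They describe the jumps of the process \eqref{rate}. We write both processes in macroscopic variables. For $0\le s\le T$ we put
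\[
\phi_n(s,\om)=\begin{cases}\E_{p_n\om}\big[e^{i\xi\cdot X_s}f(p_s)\big]&\text{if }\eps>\la^{9/10},\\[2pt]
\E_{\om}\big[e^{i\xi\cdot\mathsf X_s}f(\mathsf p_s)\big]&\text{if }\eps\le\la^{9/10},\end{cases}
\]
with $\phi_n=0$ if $E_n<0$. Rotating $\om$ rotates the whole path, and the speed is at most $2$. Hence the $\om$-derivatives of order $j$ are bounded by $C_jT^{2j}$. We claim that, for $n\le n_*$,
\begin{equation}\label{back}
\big|(-\partial_s+2ip_n\xi\cdot\om-\Gamma_n)\phi_n+K_n\phi_{n+1}\big|\lesssim\beta .
\end{equation}

In the first case the expression vanishes with $K_n^0$ and $\Gamma_n^0$, by the backward equation. All momentum transfers satisfy $|k|\ge\eps/2\ge\la^{-1/2}/r_1$, so \eqref{back} follows from \eqref{S}.

In the second case $\phi_n=\phi$ does not depend on $n$, and $\partial_s\phi=2i\xi\cdot\om\,\phi+\mathcal L\phi$, where $\mathcal L$ is the collision operator in \eqref{Boltz} for $|p|=1$. If $E_n\ge1-\la^{1/2}$, then \eqref{S} and \eqref{kk} give
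\[
|(K_n^0-\Gamma_n^0-\mathcal L)\phi|\le C\la^{1/2}\norm\phi_{C^1},\qquad|(K_n-\Gamma_n-\mathcal L)\phi|\le C(\la^{1/2}+\beta^2)\norm\phi_{C^1}.
\]
The second bound proves \eqref{back}. The first one allows us to compare the two processes. We stop the process \eqref{rate} when its energy falls below $1-\la^{1/2}$. Before that it jumps at a rate at most $C\log(1/\eps)$, so it is stopped before time $T$ with probability at most $C\la^{-1/2}T\eps\log(1/\eps)\le\la^{1/4}$. Dynkin's formula then yields
\begin{equation}\label{elin}
\big|\E_\om[e^{i\xi\cdot X_s}f(p_s)]-\phi(s,\om)\big|\lesssim\la^{1/4}.
\end{equation}

\paragraph{Conclusion.}
Fix $\tau\le T$ and $t=\tau/\la^2$. For $0\le\tau'\le\tau$ let
\[
F_n(\tau',X,p)=e^{2\tau'/T}e^{i\xi\cdot X}\chr(p)\big(\phi_n(\tau-\tau',\hat p)+f(p)-f(p_n\hat p)\big),
\]
with $F_n=0$ if $E_n<0$. The last two terms cancel on the shell. We integrate \eqref{bal} over $[0,\tau]$. By \eqref{back}, \eqref{chi} and \eqref{KG}, the symbol on its right side has modulus $\lesssim\beta+\beta^{1/2}G_n$ on the shell. Thus \eqref{shell} and Lemma \ref{lem:lyap} give
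\[
|\langle F\rangle_\tau-\langle F\rangle_0|\lesssim\beta^{1/2}.
\]
Each $\Op(F_n)$ is $e^{i\xi\cdot X}$ times a Fourier multiplier bounded by a constant. We may therefore insert \eqref{approx} at both ends. With $\Pi=\chr(p)1_{N\le n_*}$ we obtain
\[
\big|\langle\Psi_t,e^{i\xi\cdot X}f(p)\Pi\Psi_t\rangle-\langle\psi,e^{i\xi\cdot X}\phi_0(\tau,\hat p)\psi\rangle\big|\lesssim\beta^{1/4}.
\]
The case $f=1$, $\xi=0$ shows that $\norm{(1-\Pi)\Psi_t}\lesssim\beta^{1/8}$, so $\Pi$ can be removed. By Lemma \ref{lem:soft}, \eqref{mt} and polarization,
\[
\big|\big\langle\psi',e^{i\xi\cdot X}\big(m_t(p)-\phi_0(\tau,\hat p)\big)\psi\big\rangle\big|\le T^C\beta^{1/8}
\]
for all unit vectors $\psi,\psi'$ with momenta in $|p^2-1|\le\la^{3/2}$. We take $\psi'=e^{i\xi\cdot X}\psi$ and let the support of $\hat\psi$ shrink to $P$. This gives $|m_t(P)-\phi_0(\tau,P)|\le T^C\beta^{1/8}$. We finally choose $\kappa$ so small that this bound and the one in \eqref{elin} are at most $\la^\kappa$. \qed

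\section{The strong coupling limit}

We return to the units of Section 2. For $P$ in a compact subset of $\R^3\setminus\{0\}$ and large $\alpha$, the parameter $\la$ is of order $\alpha^{-1}$, condition \eqref{nonres} holds and $\eps\le\la^{9/10}$. Since $\psi_0\mapsto\psi_+$ is unitary from the continuous subspace of $h_{\varphi_0}$ onto $L^2(\R^3)$, we may assume that $\hat\psi_+\in C_c^\infty(\R^3\setminus\{0\})$. Then $\psi_0\in H^2(\R^3)$.

\subsection{Removing the classical field}

Let $\varphi^0_t=e^{-it/\alpha^2}\varphi_0$ be the freely evolving field, and put
\[
\Xi_t=W^*(\alpha^2\varphi_t^0)\Psi_t,\qquad\Phi_t=e^{-itH_\alpha}\psi_+\otimes\Omega .
\]

\begin{lemma}\label{lem:field}
If $t=\alpha^2\tau$ with $\tau$ as in Theorem \ref{thm:strong}, then $\norm{\Xi_t-\Phi_t}\to0$.
\end{lemma}

\begin{proof}
Since $W(\alpha^2\varphi_t^0)=e^{-it\mathcal N}W(\alpha^2\varphi_0)e^{it\mathcal N}$, we have $i\partial_t\Xi_t=(H_\alpha+V_{\varphi_t^0})\Xi_t$. By assumption $|V_{\varphi^0_t}(x)|\le C(1+|x|)^{-2}$. Energy conservation and \eqref{form} give $\norm{p\,\Xi_t}=\norm{p\Psi_t}\le C$.

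Let $\rho=\alpha^{-\kappa/4}$, so that $\tau\le\rho^{-1/200}$. Let $l(t)=\min\{c_0t,\rho\alpha^2\}$, where $c_0$ is the minimum of $|P|$ on the support of $\hat\psi_+$. Let $j_t=j(|x|/l(t))$, where $j$ is smooth with values in $[0,1]$, vanishes on $[0,1/2]$ and equals one on $[1,\infty)$. Then
\begin{equation}\label{cook}
\Big|\frac d{dt}\langle\Xi_t,j_t\Phi_t\rangle\Big|\le\frac C{l(t)^2}+\frac C{l(t)}\norm{1_{|x|\le l(t)}\Phi_t}.
\end{equation}
We integrate from a fixed time $t_1$ to $\alpha^2\tau$. The first term contributes $C/t_1+o(1)$.

For the second term we first consider $t\le\rho^{3/4}\alpha^2$. We apply \eqref{short} to the original Hamiltonian, with an arbitrarily small exponent in place of $\kappa$, with $\gamma$ equal to the inverse time, and with the momentum concentrating at $P$. For every $\delta>0$ this gives
\[
\norm{e^{-itH_\alpha(P)}\Omega-e^{-itP^2}\Omega}\le C_\delta\,\alpha^{\delta-1}t^{1/2}.
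\]
(If the inverse time is below $\gamma_0$, the bound is trivial.) The free wave $e^{-itp^2}\psi_+$ has norm at most $C/t$ in the region $|x|\le c_0t$. These times therefore contribute at most $C/t_1+C_\delta\alpha^\delta\rho^{1/8}+o(1)$, and we take $\delta=\kappa/64$.

For later times $t=\alpha^2s$ we bound $1_{|x|\le\rho\alpha^2}$ by a smooth function of $x/(\rho\alpha^2)$ supported in the ball of radius $2$, and expand this function in plane waves. Theorem \ref{thm:kin} gives
\[
\norm{1_{|x|\le\rho\alpha^2}\Phi_t}^2\le\int dP\,|\hat\psi_+(P)|^2\,\mathbb P_P(|\mathsf X_s|\le2\rho)+C\alpha^{-\kappa}.
\]
We split $[\rho^{3/4},\tau]$ into dyadic intervals, and use the Cauchy--Schwarz inequality and Lemma \ref{lem:return} on each. The contribution to the integral of \eqref{cook} is at most $C\rho^{1/20}\log\alpha+C\tau\rho^{-1}\alpha^{-\kappa/2}=o(1)$. The same lemma shows that $(1-j_t)\Phi_t\to0$ at the final time. Hence
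\[
|\langle\Xi_t,\Phi_t\rangle-\langle\Xi_{t_1},j_{t_1}\Phi_{t_1}\rangle|\le C/t_1+o(1).
\]

By \cite[Theorem 1]{FS}, for $\psi\in H^1$, $\varphi\in L^2$ and fixed $t_1$,
\[
\norm{e^{-it_1H_\alpha}\psi\otimes W(\alpha^2\varphi)\Omega-e^{-it_1(h_\varphi+\norm\varphi_2^2)}\psi\otimes W(\alpha^2\varphi)\Omega}\to0 .
\]
The overlap formula for coherent states gives $W^*(\alpha^2\varphi^0_{t_1})W(\alpha^2\varphi_0)\Omega\to e^{it_1\norm{\varphi_0}_2^2}\Omega$. Therefore $\langle\Xi_{t_1},j_{t_1}\Phi_{t_1}\rangle$ converges to $\langle e^{-it_1h_{\varphi_0}}\psi_0,j(|x|/c_0t_1)e^{-it_1p^2}\psi_+\rangle$. This tends to one as $t_1\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:strong}}

The Weyl operator acts only on the field. By Lemma \ref{lem:field} we may therefore replace $\Psi_t$ by $\Phi_t$ in all three statements. Part (a) then follows from \eqref{mt} and Theorem \ref{thm:kin}.

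For (b), fix $|P|$ and let $\mathcal L$ be the collision operator in \eqref{Boltz}, acting on $L^2(S^2)$. It is self-adjoint and non-positive. Its kernel is bounded below, so zero is a simple isolated eigenvalue. Since $\int(\om'-\om)|\om-\om'|^{-2}d\om'=-2\pi\om$, we have $\mathcal L\om=-2\pi^2|P|^{-1}\om$. As a function of the direction of $P$,
\[
\E_P\big[e^{i\xi\cdot\mathsf X_\tau/\sqrt\tau}f(\mathsf p_\tau)\big]=\exp\Big(\tau\big(\mathcal L+2i\tau^{-1/2}|P|\,\xi\cdot\om\big)\Big)f(|P|\,\cdot\,).
\]
The perturbation of $\mathcal L$ is bounded and tends to zero. By analytic perturbation theory, the top eigenvalue is
\[
-\frac{4|P|^2\xi^2}{3\tau}\cdot\frac{|P|}{2\pi^2}+O(\tau^{-3/2})=-\frac{D(P)\xi^2}\tau+O(\tau^{-3/2}).
\]
Its spectral projection converges to the average over $S^2$, and the rest of the semigroup decays exponentially in $\tau$. Theorem \ref{thm:kin} and dominated convergence give (b).

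For (c), let $\nu_\alpha$ be the joint law of the electron momentum $p$ and the field momentum $k$ in the state $\Phi_t$. The total momentum $P=p+k$ is conserved. By Theorem \ref{thm:kin} with $\xi=0$, the measures $\nu_\alpha$ converge weakly to a measure $\nu$. Under $\nu$, the variable $P$ has density $|\hat\psi_+|^2$, and given $P$ the variable $p$ is distributed like $\mathsf p_\tau$ in case (a) and uniformly on the sphere $|p|=|P|$ in case (b). The law of $\mathsf p_\tau$ is absolutely continuous on this sphere. Indeed, this holds on the event that a jump larger than a given size has occurred, and the probability of that event tends to one as the size tends to zero. Hence $\nu$ is absolutely continuous with respect to the surface measure on $\{2p\cdot k+k^2=0\}$.

Partition $\R^3$ into cubes $Q_i$ of side $\delta$, and let $A(\nu)$ be the matrix with entries $\nu(Q_i\times Q_j)^{1/2}$. For unit vectors $\psi$ and $\Upsilon$,
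\[
|\langle\psi\otimes\Upsilon,\Phi_t\rangle|\le\sum_{i,j}\norm{1_{Q_i}(p)\psi}\norm{1_{Q_j}(P_f)\Upsilon}A(\nu_\alpha)_{ij}\le\norm{A(\nu_\alpha)}.
\]
As $\alpha\to\infty$, $A(\nu_\alpha)\to A(\nu)$ in Hilbert--Schmidt norm. Write $\nu=\nu'+\nu''$, where $\nu''$ has arbitrarily small mass and $\nu'$ has a bounded density with compact support in $\{k\ne0,\ p+k\ne0\}$. The squared Hilbert--Schmidt norm of $A(\nu'')$ is the mass of $\nu''$. On the support of $\nu'$, the gradients of $2p\cdot k+k^2$ in $p$ and in $k$ do not vanish. So each row and each column of $A(\nu')$ has $O(\delta^{-2})$ non-zero entries, all of size $O(\delta^{5/2})$. Schur's test gives $\norm{A(\nu')}=O(\delta^{1/2})$. Since $A(\nu)\le A(\nu')+A(\nu'')$ entrywise, $\norm{A(\nu)}\to0$ as $\delta\to0$. This proves (c). \qed

\appendix

\section{Auxiliary estimates}

\begin{lemma}\label{lem:phase}
Let $m(p)$ be localized. There is a universal $C_1$ such that
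\[
\int e^{ix\cdot p}e^{-is\hh(p)}m(p)\,dp=O(\la^\infty)
\]
whenever $s\ge0$, $|x|+s\ge\beta^{-C_1}$ and $|x-2sp|\ge\beta^2(|x|+s)$ on the support of $m$.
\end{lemma}

\begin{proof}
Write $e^{-is\hh(p)}=e^{-isp^2}U(p)$ with $U(p)=e^{-is(B_0-2p\cdot B)}$. By Duhamel's formula, the derivatives of $U$ of order $j$ are bounded by $(2s\la^{4/5})^j$. We integrate by parts with the phase $x\cdot p-sp^2$. Each step gains a factor $\beta^{-C}\big(\la^{4/5}+(|x|+s)^{-1}\big)\le2\beta$.
\end{proof}

\begin{lemma}\label{lem:sphere}
Let $0<\sigma<1$ and $d\ge0$. Let $K$ be a kernel on $S^2$ with
\[
0\le K(\om,\om')\le\frac{C_0}{|\om-\om'|^2+d^2},\qquad K(\om,\om')\ge\frac1{C_0|\om-\om'|^2}\quad\text{for }|\om-\om'|\ge d .
\]
Let $w(\om)=m(\om)(1-\om\cdot e)^{-\sigma}$, where $|e|<1$ and $m:S^2\to[1,3]$ is $1$-Lipschitz. Then
\[
\int_{S^2}K(\om,\om')\big(w(\om')-w(\om)\big)d\om'\le C,
\]
with $C$ depending only on $\sigma$ and $C_0$.
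\end{lemma}

\begin{proof}
Let $\Delta(\om)=(1-\om\cdot e)^{1/2}=(1-|e|+\frac12|e||\om-\hat e|^2)^{1/2}$. This function is $1$-Lipschitz and at least $|\om-\hat e|/2$. Put $\Delta=\Delta(\om)$ and $\delta=\Delta+d$. For $|\om-\om'|\le\Delta/2$ we have $|w(\om')-w(\om)|\le C\Delta^{-2\sigma-1}|\om-\om'|$. This region contributes at most $C\Delta^{2-2\sigma}\delta^{-2}\le C\delta^{-2\sigma}$.

In the remaining region $K\le C(|\om-\om'|^2+\delta^2)^{-1}$. The integral of $w$ over any cap of radius $s$ is at most $Cs^{2-2\sigma}$, so the term $w(\om')$ contributes at most $C\delta^{-2\sigma}$. By the lower bound on $K$, the term $-w(\om)$ contributes at most $-c\,\delta^{-2\sigma}\log_+(1/\delta)$. The sum $\delta^{-2\sigma}(C-c\log_+(1/\delta))$ is bounded from above.
\end{proof}

\begin{lemma}\label{lem:return}
Let $P$ range over a compact subset of $\R^3\setminus\{0\}$. For small $\rho$ and $\rho^{3/4}\le s\le\rho^{-1/200}$,
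\[
\mathbb P_P(|\mathsf X_s|\le2\rho)\le C\rho^{1/4},\qquad s\int_s^{2s}\mathbb P_P(|\mathsf X_{s'}|\le2\rho)\,ds'\le C\rho^{2+1/10}.
\]
\end{lemma}

\begin{proof}
Let $\mathcal G=2|P|\om\cdot\nabla_X+\mathcal L$ be the generator, and let $m_l=2-\om\cdot X/\sqrt{X^2+l^2}\in[1,3]$. Then
\[
|\mathcal Lm_l|\le C,\qquad\om\cdot\nabla_Xm_l\le-c\,l^{-1}1_{|X|\le2l}.
\]
By Dynkin's formula, the expected time spent in $|X|\le2l$ during an interval of length $s'$ is at most $Cl(1+s')$, for any starting point. Put $R=s\rho^{1/100}$, so that $\rho^{0.76}\le R\le\rho^{1/200}$. It follows that the process leaves the ball $|X|\le R$ within a time $CR$ with probability at least $1/2$. By the Markov property, it stays in this ball until time $s$ with probability $O(\rho^\infty)$.

To estimate the probability of a return, consider
\[
F=m_l\,(\rho^2+X^2+|X|\,\om\cdot X)^{-3/4}.
\]
The bracket increases along the flight, since $\om\cdot\nabla_X(X^2+|X|\om\cdot X)=(|X|+\om\cdot X)^2/|X|$. It is at most $2(\rho^2+X^2)$. Lemma \ref{lem:sphere} gives $\mathcal LF\le C(\rho^2+X^2)^{-3/4}$. Hence
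\[
\mathcal GF\le\big(C-c\,l^{-1}1_{|X|\le2l}\big)(\rho^2+X^2)^{-3/4}\le C'
\]
if $l$ is a small constant. At the first exit from $|X|\le R$ we have $\om\cdot X\ge0$, and thus $F\le3R^{-3/2}$. On the other hand $F\ge c\rho^{-3/2}$ for $|X|\le2\rho$. By optional stopping, the ball $|X|\le2\rho$ is visited during $[s,2s]$ with probability at most
\[
C\rho^{3/2}(R^{-3/2}+s)+O(\rho^\infty)\le C(\rho/R)^{3/2}.
\]
This gives the first bound. By the strong Markov property, the left side of the second bound is at most $Cs\rho(1+s)(\rho/R)^{3/2}\le C\rho^{2+1/8-1/50}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDH} A. Black, R. Drogin and F. Hern\'andez, Self-consistent equations and quantum diffusion for the Anderson model, arXiv:2506.06468.

\bibitem{CGT} G. Cannizzaro, M. Gubinelli and F. Toninelli, Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$, Comm. Math. Phys. 405 (2024).

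\bibitem{CH} J.-M. Combes and P. D. Hislop, Localization for some continuous, random Hamiltonians in $d$-dimensions, J. Funct. Anal. 124 (1994), 149--180.

\bibitem{DF} W. De Roeck and J. Fr\"ohlich, Diffusion of a massive quantum particle coupled to a quasi-free thermal medium, Comm. Math. Phys. 303 (2011); arXiv:0906.5178.

\bibitem{DK} W. De Roeck and A. Kupiainen, Diffusion for a quantum particle coupled to phonons in $d\ge3$, Comm. Math. Phys. 323 (2013); arXiv:1107.4832.

\bibitem{E} L. Erd\H{o}s, Linear Boltzmann equation as the long time dynamics of an electron weakly coupled to a phonon field, J. Stat. Phys. 107 (2002), 1043--1127.

\bibitem{ESY} L. Erd\H{o}s, M. Salmhofer and H.-T. Yau, Quantum diffusion of the random Schr\"odinger evolution in the scaling limit, Acta Math. 200 (2008), 211--277.

\bibitem{EY} L. Erd\H{o}s and H.-T. Yau, Linear Boltzmann equation as the weak coupling limit of a random Schr\"odinger equation, Comm. Pure Appl. Math. 53 (2000), 667--735.

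\bibitem{FL} C. Fefferman and R. de la Llave, Relativistic stability of matter I, Rev. Mat. Iberoamericana 2 (1986), 119--213.

\bibitem{FG} R. L. Frank and Z. Gang, Derivation of an effective evolution equation for a strongly coupled polaron, Anal. PDE 10 (2017), 379--422.

\bibitem{FS} R. L. Frank and B. Schlein, Dynamics of a strongly coupled polaron, Lett. Math. Phys. 104 (2014), 911--929.

\bibitem{F} H. Fr\"ohlich, Theory of electrical breakdown in ionic crystals, Proc. R. Soc. Lond. A 160 (1937), 230--241.

\bibitem{Go} C. Gomez, Radiative transport limit for the random Schr\"odinger equation with long-range correlations, arXiv:1110.3301.

\bibitem{G} M. Griesemer, On the dynamics of polarons in the strong-coupling limit, Rev. Math. Phys. 29 (2017), 1750030.

\bibitem{He} F. Hern\'andez, Quantum diffusion via an approximate semigroup property, Probab. Math. Phys. 5 (2024).

\bibitem{KP} H. Kesten and G. C. Papanicolaou, A limit theorem for stochastic acceleration, Comm. Math. Phys. 78 (1980), 19--63.

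\bibitem{LMRSS} N. Leopold, D. Mitrouskas, S. Rademacher, B. Schlein and R. Seiringer, Landau--Pekar equations and quantum fluctuations for the dynamics of a strongly coupled polaron, Pure Appl. Anal. 3 (2021), 653--676.

\bibitem{LRSS} N. Leopold, S. Rademacher, B. Schlein and R. Seiringer, The Landau--Pekar equations: adiabatic theorem and accuracy, Anal. PDE 14 (2021), 2079--2100.

\bibitem{M} D. Mitrouskas, A note on the Fr\"ohlich dynamics in the strong coupling limit, Lett. Math. Phys. 111 (2021); arXiv:2003.11448.

\bibitem{RS} M. Reed and B. Simon, Methods of Modern Mathematical Physics IV, Academic Press, 1978.

\bibitem{Sch} T. Schmidt, The Fr\"ohlich polaron at large total momentum in $d=3$, arXiv:2610.16081.

\bibitem{Sp} H. Spohn, Derivation of the transport equation for electrons moving through random impurities, J. Stat. Phys. 17 (1977), 385--412.

\bibitem{Z} M. Zworski, Semiclassical Analysis, Graduate Studies in Mathematics 138, AMS, 2012.

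\end{thebibliography}

\end{document}
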